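\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\Ps}{{\sf P}_*}
\newcommand{\OPT}{{\sf OPT}}
\newcommand{\GOE}{{\sf GOE}}
\newcommand{\normal}{{\sf N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\,{\rm d}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{The cost of accuracy in optimizing the\\ Sherrington--Kirkpatrick Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be an $n\times n$ matrix from the Gaussian orthogonal ensemble. Montanari showed that a binary vector achieving a fraction $1-\eps$ of the maximum of $\ip{\sigma,A\sigma}$ can be found in $C(\eps)n^2$ operations. Herman, Chakrabarti, Kim and Ozgul recently obtained $C(\eps)=O(1/\eps)$, given an oracle for the solution of Parisi's variational problem. We determine the number of matrix--vector products that this task requires. It is $(1+o(1))\kappa/(\Ps\eps)$, where $\Ps$ is the Parisi constant, $\kappa=\frac12(\int_0^1\sqrt{\gamma})^2$, and $\gamma$ is the zero-temperature order parameter. The lower bound holds for all adaptive algorithms, in the range $(\log n/n)^{5/11}\ll\eps\ll1$. Our algorithm needs no oracle, and with $O(1/\eps)$ products it succeeds with probability $1-Ce^{-cn\eps^2}$.

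A variant that uses the entries of $A$ runs in time $Cn^2$, with $C$ an absolute constant, whenever $\eps\ge\log\log n/\log n$.
\end{abstract}

\section{Introduction and main results}

Let $A\sim\GOE(n)$. Thus $A$ is symmetric, and its entries on and above the diagonal are independent centered Gaussians, of variance $2/n$ and $1/n$ respectively. The Sherrington--Kirkpatrick Hamiltonian and its maximum are
\[
H(\sigma)=\frac12\ip{\sigma,A\sigma},\qquad \OPT=\max_{\sigma\in\{+1,-1\}^n}H(\sigma).
\]
Call $\sigma\in\{+1,-1\}^n$ \emph{$\eps$-optimal} if $H(\sigma)\ge(1-\eps)\OPT$. Montanari \cite{Mon} gave a message passing algorithm that finds such a vector in $C(\eps)n^2$ operations, for fixed $\eps$ and $n\to\infty$. His result assumed full replica symmetry breaking, which has since been proved \cite{Lop,Chen,OAI}. This paper studies how the cost must depend on $\eps$.

The answer involves Parisi's formula at zero temperature. For a nonnegative, nondecreasing, right-continuous and integrable function $\gamma$ on $[0,1)$, let $\Phi$ solve
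\begin{equation}\label{eq:PDE}
\Phi_t+\frac12\Phi_{xx}+\frac12\gamma(t)\Phi_x^2=0,\qquad \Phi(1,x)=|x|,
\end{equation}
and put ${\sf P}(\gamma)=\Phi(0,0)-\frac12\int_0^1t\gamma(t)\de t$. Given a standard Brownian motion $B$, define the Parisi diffusion by
\begin{equation}\label{eq:SDE}
{\rm d}X_t=\gamma(t)\Phi_x(t,X_t)\de t+{\rm d}B_t,\qquad X_0=0.
\end{equation}
The next statement collects the facts about the model that we take from the literature.

\begin{theorem}[\cite{Gue,AC,CHL,Chen}]\label{thm:known}
The functional ${\sf P}$ has a unique minimizer, denoted from now on by $\gamma$. Let $\Ps={\sf P}(\gamma)$.
\begin{itemize}
\item[$(i)$] $\OPT/n\to\Ps$ almost surely, and $\E\,\OPT\le n\Ps$ for every $n$.
\item[$(ii)$] $\gamma$ is smooth and strictly increasing on $[0,1)$.
\item[$(iii)$] $\Phi$ is continuous on $[0,1]\times\R$, and even and $1$-Lipschitz in $x$. For $T<1$, all its $x$-derivatives of positive order are bounded and continuous on $[0,T]\times\R$. There $\Phi_{xx}>0$, and $\Phi_{xxx}\le0$ for $x>0$.
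\item[$(iv)$] $\E\,\Phi_x(t,X_t)^2=t$ for all $t\in[0,1)$.
\end{itemize}
\end{theorem}
Part $(ii)$ is Theorem 1.3 of the recent preprint \cite{Chen}; full support is also proved in \cite{OAI}. Given $(ii)$, part $(iv)$ is \cite[Proposition 3]{CHL}. For $(iii)$, see \cite[Section 3.1]{Chen}. We also use the bound $\Ps\ge2/\pi>5/8$, which comes from rounding the top eigenvector of $A$.

Our first result is algorithmic.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that the following hold for all $n\ge 3$ and $\eps\in(0,1)$. Both algorithms below use a preprocessing step of cost $(C/\eps)^C$ that does not depend on $A$ or $n$.
\begin{itemize}
\item[$(a)$] There is an algorithm that makes at most $\lceil4/\eps\rceil$ products of $A$ with a vector, has complexity at most $Cn^2/\eps$, and returns an $\eps$-optimal vector with probability at least $1-Ce^{-cn\eps^2}$.
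\item[$(b)$] There is an algorithm with complexity at most
\[
Cn^2\Big(1+\frac{\log(\eps^{-1}\log n)}{\eps\log n}\Big)
\]
that returns an $\eps$-optimal vector with probability at least $1-Ce^{-cn\eps^2}-Cn^{-6}$.
\end{itemize}
\end{theorem}
By $(b)$, the constant $C(\eps)$ of \cite{Mon} can be replaced by an absolute one. The total time, preprocessing included, is linear in the size of the input for all $\eps\ge\log\log n/\log n$.

\begin{remark}[Computation model]
As in \cite{Mon}, we count floating point operations. Comparisons, integer parts, table look-ups, and uniform or Gaussian samples cost one unit each. So do evaluations of elementary functions, and of the Gaussian distribution function and its inverse. The algorithms have no access to $\gamma$ or $\Phi$. The preprocessing step solves one rational linear program. Probabilities refer jointly to $A$ and the randomness of the algorithm.
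\end{remark}

Our second result shows that the order $1/\eps$ in $(a)$ cannot be improved, and identifies the constant. A \emph{$(k,K)$-algorithm} sees $A$ only through $k$ rounds of queries. In each round it submits a prescribed positive number of vectors, $K$ in total, and receives their products with $A$. The queries and the output $\sigma\in\{+1,-1\}^n$ are arbitrary measurable functions of the earlier answers and of a random seed. This class contains $k$ iterations of any message passing, gradient or Lanczos method, separable or not. Define
\begin{equation}
\kappa=\frac12\Big(\int_0^1\sqrt{\gamma(t)}\de t\Big)^2 .
\end{equation}
We will see that $\int_0^1\gamma=1$, so that $0<\kappa<1/2$.

\begin{theorem}\label{thm:sharp}
For every $\eta>0$ there are $k_0,C<\infty$ such that the following hold for $k\ge k_0$.
\begin{itemize}
\item[$(a)$] If $k\le\sqrt n$, there is a $(k,k)$-algorithm, with complexity $Ckn^2+k^C$, such that
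\[
\E\Big(\Ps-\frac{\kappa+\eta}{k}-\frac{H(\sigma)}n\Big)_+\le\frac C{\sqrt n}.
\]
\item[$(b)$] If $K\le n$, then for every $(k,K)$-algorithm, with probability at least $1-C/n$,
\[
\frac{H(\sigma)}n\le\Ps-\frac{\kappa-\eta}{k}+C\Big(\frac{K\log n}{n}\Big)^{5/6}+C\Big(\frac{\log n}n\Big)^{1/2}.
\]
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:Q}
Let $\eps=\eps_n\to0$ with $\eps_n(n/\log n)^{5/11}\to\infty$. Let $Q_n$ be the least number of adaptive matrix--vector products with which an $\eps$-optimal vector can be found with probability at least $1/2$. Then
\[
Q_n=(1+o(1))\,\frac{\kappa}{\Ps\,\eps}.
\]
\end{corollary}

Part $(b)$ also rules out parallel speedups: for fixed $k$, submitting $o(n/\log n)$ vectors per round does not improve the constant $\kappa$. Part $(a)$, with $k=\lfloor\sqrt n\rfloor$, gives $\E\{\OPT-H(\sigma)\}\le C\sqrt n$ in polynomial time.

The loss $\kappa/k$ is caused by a delay. A good algorithm builds $\sigma$ as the endpoint of a martingale driven by the answers to its queries. Each increment must be known before it can be multiplied by $A$, so the martingale runs one step ahead of its noise. We show that a step of length $\delta$ at time $t$ then costs $\gamma(t)\delta^2/2$. Minimizing the total cost of $k$ steps gives $\kappa/k$.

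Two questions remain open. We do not prove the lower bound for $\eps$ between $n^{-1/2}$ and $(\log n/n)^{5/11}$, and we have no efficient algorithm for $\eps\ll n^{-1/2}$. Also, Theorem \ref{thm:sharp}$(b)$ bounds the number of products and not the running time, as Theorem \ref{thm:main}$(b)$ shows.

Section \ref{sec:algo} analyzes an iteration driven by an arbitrary scalar martingale. Section \ref{sec:proof} chooses the martingale and proves Theorems \ref{thm:main}$(a)$ and \ref{thm:sharp}$(a)$. Section \ref{sec:lower} proves the lower bound, and Section \ref{sec:fast} proves Theorem \ref{thm:main}$(b)$.

\subsection{Further background}

El Alaoui, Montanari and Sellke \cite{AMS} reformulated the algorithm of \cite{Mon} at zero temperature and extended it to mixed $p$-spin models. They also related its value to a control problem over martingales; see \cite{Mou} for a similar form of Parisi's formula. Jekel, Sandhu and Shi \cite{JSS} gave a different algorithm, based on Hessian ascent.

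The closest work is that of Herman, Chakrabarti, Kim and Ozgul \cite{HCKO}. Assuming Theorem \ref{thm:known}$(iv)$ and unit-cost access to $\gamma$, $\Phi_x$ and $\Phi_{xx}$, they find an $\eps$-optimal vector with $O(1/\eps)$ products and $O(n^2/\eps)$ operations. Their failure probability is at most $\alpha$ when $n\ge C\eps^{-2}\log^2(e/\eps)\log(C/\alpha)$. They leave open whether these exponents are optimal. The order $1/\eps$ in Theorem \ref{thm:main}$(a)$ is therefore theirs, and that part removes the oracle and the factor $\log^2(e/\eps)$. The lower bound, the sharp constant and Theorem \ref{thm:main}$(b)$ appear to be new.

Our iteration shares two ingredients with \cite{HCKO}. The first is Reeves's construction of exactly Gaussian observations \cite{Ree}, which rests on the conditioning technique of Bolthausen \cite{Bol}. The second is to let one product drive the diffusion over a whole time interval. We replace the numerical integration of \eqref{eq:SDE} by a linear program.

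On the side of lower bounds, Huang and Sellke \cite{HS} determined the limiting value achievable by Lipschitz algorithms. Here that value is $\Ps$ itself, and our concern is the rate at which it is approached. Matrix--vector query bounds for the top eigenvector problem were proved in \cite{SAR}. Aronow and Lopatto \cite{AL} showed, by a nonconstructive argument, that $\Ps-\E\,\OPT/n=O(n^{-2/3})$. They also proved an upper tail bound for $\OPT$ with exponent $6/5$, the reciprocal of the exponent in Theorem \ref{thm:sharp}$(b)$.

\subsection{Notations}

We write $|x|$ for the Euclidean norm, $\|Y\|_p$ for the $L^p$ norm of a random variable, and $\Pi^\perp=I-\Pi$ for a projector $\Pi$. Constants $c,C$ may change from line to line. We use the inequalities of Hoeffding, Bernstein, Hanson--Wright and Talagrand (for convex Lipschitz functions) as stated in \cite{Ver}. We also use Burkholder's inequality \cite{Bur}: for $p\ge2$, a martingale transform with multipliers in $[-1,1]$ increases the $L^p$ norm by a factor of at most $p-1$.

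\section{A general iterative algorithm}\label{sec:algo}

We first describe what a $(k,K)$-algorithm observes, for $K\le n$. Index the queries of round $j$ by $\alpha\in J_j$. By Gram--Schmidt, adding vectors if necessary, we may assume that all the queries $v_\alpha$ are orthonormal. Let $\Pi_j$ project onto the span of the queries of the first $j$ rounds. Using fresh vectors $w^\alpha\sim\normal(0,I_n)$, define the \emph{observations} of round $j$ by
\begin{equation}\label{eq:obs}
g^\alpha=\sqrt n\,\Pi_j^\perp Av_\alpha+\Pi_jw^\alpha\quad(\alpha\in J_j),\qquad
Z_j=\big(\sqrt n\ip{v_\alpha,Av_\beta}\big)_{\alpha,\beta\in J_j}.
\end{equation}
Since $A$ is symmetric, $\Pi_{j-1}Av_\alpha$ is known from earlier answers. Hence the observations determine the answers. We may therefore regard the queries and the output as functions of the earlier observations and of a seed $\omega$ that is independent of $A$ and the $w^\alpha$. The following lemma is a block version of the construction in \cite{Ree}.

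\begin{lemma}\label{lem:cond}
The variables $\omega$, $(g^\alpha)$, $(Z_j)$ are mutually independent, with $g^\alpha\sim\normal(0,I_n)$ and $Z_j/\sqrt{|J_j|}\sim\GOE(|J_j|)$. Put $\hat a_\alpha=\ip{\sigma,v_\alpha}/\sqrt n$. Then
\begin{equation}\label{eq:energy}
\frac{H(\sigma)}n=\frac1n\sum_{j=1}^k\sum_{\alpha\in J_j}\hat a_\alpha\ip{\Pi_j^\perp\sigma,g^\alpha}+\frac1{2\sqrt n}\sum_{j=1}^k\ip{\hat a_{J_j},Z_j\hat a_{J_j}}+\xi,
\end{equation}
where, given the seed and all observations, $\xi$ is a centered Gaussian of variance at most $1/(2n)$.
\end{lemma}
\begin{proof}
Condition on $\omega$ and on the observations of the first $j-1$ rounds. Suppose inductively that $\Pi_{j-1}^\perp A\Pi_{j-1}^\perp$ is then distributed as the same compression of an independent copy of $A$. Write it in an orthonormal basis that starts with $(v_\alpha)_{\alpha\in J_j}$. By orthogonal invariance, $Z_j$, the vectors $\sqrt n\Pi_j^\perp Av_\alpha\sim\normal(0,\Pi_j^\perp)$, and $\Pi_j^\perp A\Pi_j^\perp$ are independent, and $Z_j$ has the stated law. Adding $\Pi_jw^\alpha$ makes $g^\alpha$ standard. This proves the first claim and completes the induction.

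To get \eqref{eq:energy}, split $\sigma$ into its components along the $k$ blocks and $\Pi_k^\perp\sigma$, and expand $H$. The remainder is $\xi=H(\Pi_k^\perp\sigma)/n$, whose conditional variance is $|\Pi_k^\perp\sigma|^4/(2n^3)$.
\end{proof}

Our algorithm runs the same scalar process on each coordinate.

\begin{description}
\item[Schemes.] A \emph{scheme of depth $k$} consists of a martingale $(M_j,\cF_j)_{0\le j\le k+1}$ with $M_0=0$ and $|M_j|\le1$, and standard Gaussians $G_0,\dots,G_k$. Each $G_j$ is $\cF_{j+1}$-measurable and independent of $\cF_j$. Put
\[
\Delta_j=M_j-M_{j-1},\qquad a_j=\|\Delta_j\|_2,\qquad b_j=\E\{\Delta_{j+1}G_j\},\qquad V=\sum_{j=1}^ka_jb_j .
\]
We call $V$ the \emph{value} of the scheme. Let $\tau_j=(k+2-j)/k$. The scheme is \emph{$L$-regular} if
\begin{equation}\label{eq:reg}
\frac1{Lk}\le a_j^2\le\frac Lk,\qquad |b_j|\le\frac{L\tau_j^{2/5}}{\sqrt k},\qquad \E\{\Delta_j^2\,|\,\cF_{j-1}\}\le s_j^2:=\frac{L\tau_j^{-6/5}}k ,
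\end{equation}
where $1\le j\le k$ in the first two conditions and $1\le j\le k+1$ in the third. It is \emph{Markov} if, given $\cF_j$ and $G_j$, the law of $M_{j+1}$ is a kernel $\pi_j(\,\cdot\,|M_j,G_j)$.

\item[The iteration.] Given a Markov scheme, set $m^0=0$ and draw $g^0\sim\normal(0,I_n)$. For $j=1,\dots,k$:
\begin{enumerate}
\item Draw $m^j_i\sim\pi_{j-1}(\,\cdot\,|m_i^{j-1},g_i^{j-1})$ independently for $i\le n$, and put $d^j=m^j-m^{j-1}$.
\item Let $v_j=\Pi_{j-1}^\perp d^j/|\Pi_{j-1}^\perp d^j|$. If the denominator vanishes, take a unit vector orthogonal to $v_1,\dots,v_{j-1}$ by a fixed rule.
\item Compute $Av_j$, and form $g^j$ as in \eqref{eq:obs}.
\end{enumerate}
Finally draw $m^{k+1}$ as in step 1, and output independent signs $\sigma_i$ with means $m_i^{k+1}$.
\end{description}

\begin{theorem}\label{thm:analysis}
For an $L$-regular Markov scheme of depth $k\le\sqrt n$, and $2\le p\le n$,
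\[
\Big\|\frac{H(\sigma)}n-V\Big\|_p\le C(L)\Big(\sqrt{\frac pn}+\frac{kp}n\Big).
\]
\end{theorem}
\begin{proof}
Let $S$ be a random sign with conditional mean $M_{k+1}$. By Lemma \ref{lem:cond}, the rows $((m^j_i)_j,(g_i^j)_j,\sigma_i)$ are i.i.d.\ copies of $((M_j)_j,(G_j)_j,S)$. Let $\cG_j$ be generated by $m^1,\dots,m^j$ and $g^0,\dots,g^{j-1}$. Then $v_j$ and $\Pi_j$ are $\cG_j$-measurable, and $\Pi_jm^j=m^j$. Given $\cG_j$, the pairs $(\sigma_i-m_i^j,g_i^j)$ are independent and centered.

The vector $\hat a$ is independent of $(Z_j)$, and $|\hat a|\le1$. So the last two terms of \eqref{eq:energy} have $L^p$ norm at most $C\sqrt{p/n}$. The first term is $\sum_j\hat a_j\hat b_j$, where $\hat b_j=\ip{\Pi_j^\perp\sigma,g^j}/n$. We bound the three sums in
\begin{equation}\label{eq:three}
\sum_j\hat a_j\hat b_j-V=\sum_ja_j(\hat b_j-b_j)+\sum_jb_j(\hat a_j-a_j)+\sum_j(\hat a_j-a_j)(\hat b_j-b_j).
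\end{equation}

\emph{First sum.} We have $n\hat b_j=\ip{\sigma-m^j,g^j}-R_j$, with $R_j=\ip{\sigma-m^j,\Pi_jg^j}$. The first term is a sum of $n$ independent copies of $(S-M_j)G_j$, which has mean $b_j$. By Cauchy--Schwarz,
\[
|\E\{(S-M_j)G_j|\cF_j\}|=|\E\{\Delta_{j+1}G_j|\cF_j\}|\le\min(s_{j+1},1).
\]
Since ${\rm tr}\,\Pi_j\le k$, this gives $|\E\{R_j|\cG_j\}|\le k\min(s_{j+1},1)$. Write $4R_j=|\Pi_j(\sigma-m^j+g^j)|^2-|\Pi_j(\sigma-m^j-g^j)|^2$ and apply the Hanson--Wright inequality given $\cG_j$. We obtain
\[
\|R_j\|_{2p}\le k\min(s_{j+1},1)+C(\sqrt{kp}+p).
\]
As $k\le\sqrt n$ and $p\le n$, it follows that
\begin{equation}\label{eq:bhat}
\|\hat b_j-b_j\|_{2p}\le C\sqrt{p/n}.
\end{equation}
Since $\sum_ja_j^2\le1$, both $S\sum_ja_jG_j$ and $\sum_ja_jM_jG_j$ are subgaussian with an absolute constant. Also $\sum_ja_j\le\sqrt k$ and $\sum_ja_js_{j+1}\le C$, by \eqref{eq:reg}. Hence the first sum in \eqref{eq:three} has $L^p$ norm at most $C(\sqrt{p/n}+kp/n)$.

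\emph{Second sum.} Let $e^j=a_jv_j-d^j/\sqrt n$. Since $d^j=\Pi_{j-1}d^j+|\Pi_{j-1}^\perp d^j|v_j$,
\[
\sqrt n\,|e^j|\le2|\Pi_{j-1}d^j|+\big||d^j|-a_j\sqrt n\big| .
\]
We have $\E\{|\Pi_{j-1}d^j|^2|\cG_{j-1}\}\le ks_j^2$ and $\E|d^j|^2=na_j^2$. The coordinates of $d^j$ are bounded by $2$, and are independent both unconditionally and given $\cG_{j-1}$. Talagrand's inequality therefore yields
\begin{equation}\label{eq:e}
\big\||e^j|\big\|_{2p}\le C\,\frac{\sqrt k\,s_j+\sqrt p}{\sqrt n}\le C\tau_j^{-3/5}\sqrt{p/n}.
\end{equation}
Using $\ip{m^{j-1},v_j}=0$, one checks the two identities
\begin{align}
\hat a_j-a_j&=-\ip{e^j,v_j}+\frac{\ip{\sigma-m^j,v_j}}{\sqrt n},\label{eq:id1}\\
a_j(\hat a_j-a_j)&=\Big[\frac{|d^j|^2}{2n}-\frac{a_j^2}2+\frac{\ip{\sigma-m^j,d^j}}n\Big]-\frac{|e^j|^2}2+\frac{\ip{\sigma-m^j,e^j}}{\sqrt n}.\label{eq:id2}
\end{align}
By \eqref{eq:e}, \eqref{eq:id1} and Hoeffding's inequality given $\cG_j$,
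\begin{equation}\label{eq:ahat}
\|\hat a_j-a_j\|_{2p}\le C\tau_j^{-3/5}\sqrt{p/n}.
\end{equation}
In the same way, the last two terms of \eqref{eq:id2} have $L^p$ norm at most $C\tau_j^{-6/5}p/n$.

Multiply \eqref{eq:id2} by $\lambda_j=b_j/a_j$, which satisfies $|\lambda_j|\le C\tau_j^{2/5}$, and sum over $j$. The last two terms contribute at most $C(p/n)\sum_j\tau_j^{-4/5}\le Ckp/n$. The brackets contribute the average of $n$ independent copies of the centered variable
\[
S\sum_j\lambda_j\Delta_j-\sum_j\lambda_jM_{j-1}\Delta_j-\frac12\sum_j\lambda_j(\Delta_j^2+a_j^2).
\]
Note that $\sum_{j\le k}\Delta_j^2=M_k^2-2\sum_{j\le k}M_{j-1}\Delta_j$. Thus Burkholder's inequality bounds the $L^r$ norm of this variable by $Cr$, for all $r\ge2$. By Bernstein's inequality, the average has $L^p$ norm at most $C\sqrt{p/n}$.

\emph{Third sum.} By \eqref{eq:bhat} and \eqref{eq:ahat}, its $L^p$ norm is at most $C(p/n)\sum_j\tau_j^{-3/5}\le Ckp/n$.
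\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Choosing the martingale}

In this subsection $M_t=\Phi_x(t,X_t)$, $u_t=\Phi_{xx}(t,X_t)$ and $\chi(t)=\E u_t$. Part $(a)$ of the next lemma goes back to \cite{Mon,AMS}. Estimates related to $(b)$ and $(c)$ appear in \cite{HCKO} and \cite{AL} respectively. We include short proofs.

\begin{lemma}\label{lem:parisi}
\begin{itemize}
\item[$(a)$] $M_t=\int_0^tu_s\de B_s$, and $M_t\to M_1\in\{+1,-1\}$ as $t\to1$. Moreover $\chi(t)=\int_t^1\gamma$, $\chi(0)=1$ and $\int_0^1\chi=\Ps$.
\item[$(b)$] $\chi(t)\le C(1-t)^{2/5}$ and $\sup_x\Phi_{xx}(t,x)\le C(1-t)^{-3/5}$.
\item[$(c)$] $\gamma(t)\ge ct$ on $[0,1)$.
\end{itemize}
\end{lemma}
\begin{proof}
Differentiating \eqref{eq:PDE} and applying It\^o's formula gives
\begin{equation}\label{eq:ito}
{\rm d}M_t=u_t\de B_t,\qquad {\rm d}u_t=-\gamma(t)u_t^2\de t+\Phi_{xxx}(t,X_t)\de B_t .
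\end{equation}
By Theorem \ref{thm:known}$(iv)$, $\E u_t^2=1$. Hence $\chi(0)=1$ and $\chi'=-\gamma$. The bounded martingale $M$ has a limit with $\E M_1^2=1$, so $M_1$ is a sign. Consequently $\E|M_1-M_t|=\E(1-M_t^2)=1-t$. H\"older's inequality with exponents $10/9$ and $10$ gives
\[
\int_t^1\chi=\E\{(M_1-M_t)(B_1-B_t)\}\le C(1-t)^{9/10+1/2}.
\]
As $\chi$ is nonnegative and nonincreasing, $\chi(t)\le C(1-t)^{2/5}$. It follows that $\chi(t)=\int_t^1\gamma$ and $\gamma(t)\le\chi(t)/(1-t)\le C(1-t)^{-3/5}$.

By convexity, $\Phi(t,x)-\Phi(t,0)\le x\Phi_x(t,x)\le|x|$. Letting $t\to1$ gives $M_1X_1=|X_1|$. It\^o's formula gives $\E|X_1|=\Phi(0,0)+\frac12\int_0^1t\gamma$, while \eqref{eq:SDE} gives $\E M_1X_1=\E M_1B_1+\int_0^1t\gamma$. Therefore $\int_0^1\chi=\E M_1B_1=\Ps$.

To bound $\Phi_{xx}$, start the diffusion from $x$ at time $t$, and let $s=(1+t)/2$. The equations \eqref{eq:ito} still hold, and $\E\int_t^su_r^2\de r\le1$ because $|M|\le1$. Thus $\E u_r\ge\Phi_{xx}(t,x)-\gamma(s)$ for $r\in[t,s]$, while $\int_t^s\E u_r\de r\le\sqrt{s-t}$. So $\Phi_{xx}(t,x)\le\gamma(s)+(s-t)^{-1/2}$, which proves $(b)$.

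For $(c)$, let $f=-\Phi_{xxx}$, which is odd in $x$. For $x>0$ we have $f\ge0$ and
\[
f_t+\tfrac12f_{xx}+\gamma\Phi_xf_x=-3\gamma\Phi_{xx}f\le0 .
\]
At no time does $f$ vanish identically, since $\Phi(t,\cdot)$ is Lipschitz and strictly convex. The strong maximum principle and Hopf's lemma, applied on $[0,1/2]\times[0,\infty)$ with time reversed, give $f_x(0,0)>0$. Hence $\E f(t,X_t)^2=(f_x(0,0)^2+o(1))t$ as $t\to0$. Differentiating $\E u_t^2=1$ with \eqref{eq:ito} gives $2\gamma(t)\E u_t^3=\E f(t,X_t)^2$. This proves $(c)$ near $0$, and monotonicity extends it to $[0,1)$.
\end{proof}

Let $\phi$ be a $C^2$ bijection of $[0,1]$ with $\phi'>0$. Put $t_j=\phi(j/(k+1))$ and $\delta_j=t_j-t_{j-1}$. The martingale $(M_{t_j})_{j\le k+1}$, with $G_j=(B_{t_{j+1}}-B_{t_j})/\sqrt{\delta_{j+1}}$, is a scheme of depth $k$. It has $a_j=\sqrt{\delta_j}$ and $b_j=\delta_{j+1}^{-1/2}\int_{t_j}^{t_{j+1}}\chi$, so its value is exactly
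\begin{equation}\label{eq:Vphi}
V_k(\phi)=\sum_{j=1}^k\sqrt{\frac{\delta_j}{\delta_{j+1}}}\int_{t_j}^{t_{j+1}}\chi(t)\de t .
\end{equation}
For $j\le k$, the ratios $k\delta_j$ and $(1-t_j)/\tau_j$ are bounded above and below by positive constants. So by Lemma \ref{lem:parisi}$(b)$ the scheme is $L$-regular, with $L$ depending only on $\phi$. For $j=k+1$, the last condition in \eqref{eq:reg} holds simply because $s_{k+1}\ge1$.

\begin{lemma}\label{lem:grid}
For $\phi(s)=s$ we have $V_k(\phi)\ge\Ps-1/(k+1)$. For every $\eta>0$ there is a polynomial $\phi$ as above, with rational coefficients, such that $\lim_{k\to\infty}k(\Ps-V_k(\phi))<\kappa+\eta$.
\end{lemma}
\begin{proof}
By \eqref{eq:Vphi},
\[
\Ps-V_k(\phi)=\int_0^{t_1}\chi+\sum_{j=1}^k\Big(1-\sqrt{\delta_j/\delta_{j+1}}\Big)\int_{t_j}^{t_{j+1}}\chi .
\]
The first claim follows from $\chi\le1$. In general, $k(1-\sqrt{\delta_j/\delta_{j+1}})$ equals $\phi''/(2\phi')$ evaluated at $j/(k+1)$, up to a uniform $o(1)$ error. Therefore
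\begin{equation}\label{eq:limit}
\lim_{k\to\infty}k(\Ps-V_k(\phi))=\phi'(0)+\frac12\int_0^1\phi''(s)\chi(\phi(s))\de s=\frac12\Big(U(0)+\int_0^1U\gamma\Big),
\end{equation}
where $U=\phi'\circ\phi^{-1}$ and we integrated by parts. Every positive $C^1$ function $U$ with $\int_0^1U^{-1}=1$ arises in this way. By scaling, it suffices to make $(U(0)+\int U\gamma)\int U^{-1}$ close to $2\kappa$.

For small $\lambda>0$, take a smooth approximation of $(\min(\gamma,1/\lambda)+\lambda)^{-1/2}$. Modify it on $[0,\lambda^2]$, keeping its values in $[\lambda,\lambda^{-1/2}]$, so that $U(0)=\lambda$. As $\lambda\to0$, both $\int U\gamma$ and $\int U^{-1}$ tend to $\int\sqrt\gamma$. Finally, the middle expression in \eqref{eq:limit} is continuous in $\phi\in C^2$, so $\phi$ can be taken to be a rational polynomial.
\end{proof}

\subsection{A linear program, and the end of the proof}

The scheme just defined depends on $\Phi$. We now compute one that is almost as good, using only the fact that the first one exists.

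\begin{lemma}\label{lem:LP}
Fix $\phi$ as in Lemma \ref{lem:grid}. In time $(Ck)^C$ one can compute a $C$-regular Markov scheme of depth $k$ with value at least $V_k(\phi)-k^{-3}/2$. Its kernels can be sampled in $O(\log(k+1))$ operations. The constants depend only on $\phi$.
\end{lemma}
\begin{proof}
Let $L$ be the regularity constant of the scheme \eqref{eq:Vphi}. Let $\zeta=c_0k^{-4}$, where $c_0=c_0(\phi)$ is small and $1/\zeta$ is an integer. The state space is $\mathcal M=\frac{\zeta}{k+1}\mathbb Z\cap[-1,1]$.

Split $\R$ into $J$ intervals of equal Gaussian mass. Let $\hat G$ be a quantization of $G$ that takes a different rational value, close to the conditional mean, on each interval. We can arrange $\|G-\hat G\|_2\le\zeta$ with $J=O(\zeta^{-3})$. Indeed, after clipping $G$ at $\pm2\sqrt{\log J}$, its squared oscillations on the intervals sum to $O(\log J)$.

The unknowns of the program are the joint laws $p_j$ of $(M_j,\hat G_j,M_{j+1})$, for $0\le j\le k$, with $M_j,M_{j+1}\in\mathcal M$. We maximize $\sum_{j=1}^k\sqrt{\delta_j}\,\E\{\Delta_{j+1}\hat G_j\}$ subject to the following conditions.
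\begin{enumerate}
\item $M_0=0$, and $M_j$ has the same law under $p_{j-1}$ and $p_j$. Under $p_j$, the variable $\hat G_j$ is uniform on its $J$ values and independent of $M_j$.
\item $\E\{\Delta_{j+1}|M_j\}=0$ and $\E\{\Delta_{j+1}^2|M_j\}\le2Lk^{-1}\tau_{j+1}^{-6/5}$, for $0\le j\le k$.
\item $|\E\Delta_j^2-\delta_j|\le12\zeta$ and $|\E\{\Delta_{j+1}\hat G_j\}|\le2Lk^{-1/2}\tau_j^{2/5}$, for $1\le j\le k$.
\end{enumerate}
These conditions are linear in $(p_j)$, once the conditional expectations are multiplied by $\PP(M_j=m)$. Round the irrational upper bounds up by a factor of at most $2$, and approximate $\sqrt{\delta_j}$ to within $\zeta$. The result is a rational linear program of size polynomial in $k$, which is solvable in polynomial time \cite{Kha}.

Any feasible point defines a Markov scheme: draw $M_{j+1}$ from $p_j(\,\cdot\,|M_j,\hat G_j)$. By induction, its triples have the laws $p_j$. It satisfies $|b_j-\E\{\Delta_{j+1}\hat G_j\}|\le\zeta$ and $|a_j-\sqrt{\delta_j}|\le C\zeta\sqrt k$. Hence it is $C$-regular, and its value is within $C\zeta k$ of the objective. Sampling takes two binary searches.

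It remains to exhibit a good feasible point. Let $\Delta_j$ now denote the increments of the scheme \eqref{eq:Vphi}. Set $\tilde M_0=0$, and let $\tilde M_j$ be an unbiased random rounding of $\tilde M_{j-1}+(1-\zeta)\Delta_j$ to a neighboring point of $\frac\zeta{k+1}\mathbb Z$. This is a martingale with $|\tilde M_j-(1-\zeta)M_{t_j}|\le\zeta$, so it stays in $\mathcal M$. Its increments satisfy $|\tilde\Delta_j-\Delta_j|\le3\zeta$. Therefore
\[
|\tilde\Delta_j^2-\Delta_j^2|\le12\zeta,\qquad|\E\{\tilde\Delta_{j+1}\hat G_j\}-\E\{\Delta_{j+1}G_j\}|\le7\zeta .
\]
So the laws of $(\tilde M_j,\hat G_j,\tilde M_{j+1})$ are feasible, with objective at least $V_k(\phi)-C\zeta k$. A small enough $c_0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}$(a)$]
Let $k=\lceil4/\eps\rceil$. If $k>\sqrt n$, then $n\eps^2\le25$ and the probability bound is vacuous for $C$ large. Otherwise run the iteration with the scheme of Lemma \ref{lem:LP} for $\phi(s)=s$. By Lemma \ref{lem:grid} its value is at least $\Ps-1/k\ge\Ps-\eps/4$. The cost is $k$ products and $O(k^2n)$ further operations.

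Apply Theorem \ref{thm:analysis} with $p=cn\eps^2$ and $c$ small; if $p<2$ there is again nothing to prove. Markov's inequality gives
\begin{equation}\label{eq:tail1}
\PP\big(H(\sigma)/n<\Ps-3\eps/8\big)\le Ce^{-cn\eps^2}.
\end{equation}
By Theorem \ref{thm:known}$(i)$ and Gaussian concentration, $\OPT/n\le\Ps+\eps/8$ with probability at least $1-e^{-n\eps^2/64}$. On this event, since $\Ps>5/8$,
\begin{equation}\label{eq:tail2}
(1-\eps)\OPT/n\le\Ps-\eps/2 .
\end{equation}
The claim follows from \eqref{eq:tail1} and \eqref{eq:tail2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}$(a)$]
Use the polynomial $\phi$ of Lemma \ref{lem:grid} in Lemma \ref{lem:LP}, and apply Theorem \ref{thm:analysis} with $p=2$.
\end{proof}

\section{The lower bound}\label{sec:lower}

We first bound the value of a scalar martingale that runs ahead of its noise. We then extract such a martingale from an arbitrary algorithm.

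\subsection{The price of a delay}

Let $W$ be a Brownian motion in a filtration $(\cF_t)_{t\in[0,1]}$. Let $|S|\le1$ and $N_t=\E\{S|\cF_t\}$. Suppose that $0=t_0\le t_1\le\dots\le t_{k+1}=1$ and $\rho\in[0,1]$ satisfy
\begin{equation}\label{eq:ahead}
\E N_{t_{j-1}}^2\ge t_j-\rho\qquad(1\le j\le k+1).
\end{equation}
Put $I_j=[t_{j-1},t_j)$, $\delta_j=t_j-t_{j-1}$, and
\[
F(t)=\E N_t^2-t+\rho,\qquad \ell=\Ps-\E\{SW_1\}+\rho/2 .
\]

\begin{lemma}\label{lem:delay}
We have $\ell\ge0$, and the following hold.
\begin{itemize}
\item[$(a)$] $\frac12\sum_j\delta_j^2\le\int_0^1F\le\rho+C\ell^{4/5}$.
\item[$(b)$] For every $\eta>0$ there is $k_0(\eta)$ such that $\ell\ge(\kappa-\eta)/k$ whenever $k\ge k_0(\eta)$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{eq:ahead}, $F(t)\ge t_j-t\ge0$ on $I_j$. This gives the first inequality in $(a)$.

\emph{Duality.} We start from the verification argument for Parisi's equation, as in \cite{AMS,Mou}, and keep the remainder. Let $Y_t=W_t+\int_0^t\gamma(s)N_s\de s$ and $P_t=\Phi_x(t,Y_t)$. Apply It\^o's formula on $[0,T]$ and let $T\to1$. This gives the first of the identities
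\[
\E|Y_1|=\Phi(0,0)+\int_0^1\gamma\,\E\{N_tP_t-P_t^2/2\}\de t,\qquad
\E\{SY_1\}=\E\{SW_1\}+\int_0^1\gamma\,\E N_t^2\de t ,
\]
and the second follows from the definition of $N$. Since $SY_1\le|Y_1|$ and $\int_0^1\gamma=1$, we obtain
\begin{equation}\label{eq:dual}
2\ell\ge\int_0^1\gamma F\de t+\int_0^1\gamma\,\E(N_t-P_t)^2\de t .
\end{equation}
In particular $0\le\ell\le3$. By Lemma \ref{lem:parisi}$(c)$, also $2\ell\ge c\int_{I_j}t(t_j-t)\de t\ge c\delta_j^3/6$. Hence
\begin{equation}\label{eq:mesh}
\max_j\delta_j\le C\ell^{1/3}.
\end{equation}

\emph{Stability.} Let $X$ solve \eqref{eq:SDE} driven by $W$, and put $M_t=\Phi_x(t,X_t)$ and $D_t=N_t-M_t$. Fix $T\in(0,1)$ and let $T'=(1+T)/2$. For $t\le T'$,
\[
|Y_t-X_t|\le\int_0^1\gamma|N_s-P_s|\de s+C_T\int_0^t|Y_s-X_s|\de s .
\]
Gronwall's lemma and \eqref{eq:dual} give $\E(Y_t-X_t)^2\le C_T\ell$, and therefore $\E(P_t-M_t)^2\le C_T\ell$. Using \eqref{eq:dual} once more, $\int_T^{T'}\gamma\,\E D_t^2\de t\le C_T\ell$. As $D$ is a martingale and $\gamma(T)>0$,
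\begin{equation}\label{eq:stab}
\E D_t^2\le C_T\,\ell\qquad(t\le T).
\end{equation}

\emph{Proof of $(a)$.} Recall that $\E M_t^2=t$. For $t\le1/2$, \eqref{eq:stab} gives $F(t)\le\rho+C(\sqrt{t\ell}+\ell)$. Use this on $[0,\tau]$, and use \eqref{eq:dual} with $\gamma\ge c\tau$ on $[\tau,1)$. For $0<\tau\le1/2$ we get
\[
\int_0^1F\le\rho+C\big(\tau^{3/2}\sqrt\ell+\ell/\tau\big).
\]
Now take $\tau=\ell^{1/5}/3$, which is positive by \eqref{eq:mesh}.

\emph{Proof of $(b)$.} Fix $T,\theta\in(0,1)$. Let $\nu_j=\E(D_{t_j\wedge T}-D_{t_{j-1}\wedge T})^2$, so that $\sum_j\nu_j\le C_T\ell$. For $t\in I_j\cap[0,T]$ we have $\E(M_t-M_{t_{j-1}})^2=t-t_{j-1}$. Hence $\E(N_t-N_{t_{j-1}})^2\ge t-t_{j-1}-2\sqrt{\delta_j\nu_j}$. Adding \eqref{eq:ahead},
\[
F(t)\ge\delta_j-2\sqrt{\delta_j\nu_j}\ge(1-\theta)\delta_j-\nu_j/\theta .
\]
Insert this in \eqref{eq:dual}. By \eqref{eq:mesh} and two applications of Cauchy--Schwarz,
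\begin{align*}
2\ell&\ge(1-\theta)\sum_j\delta_j\int_{I_j\cap[0,T]}\gamma-\frac{\gamma(T)}{\theta}\max_j\delta_j\sum_j\nu_j\\
&\ge\frac{1-\theta}{k+1}\Big(\int_0^T\sqrt\gamma\Big)^2-C_{T,\theta}\,\ell^{4/3}.
\end{align*}
We may assume $\ell\le1/k$, in which case the last term is $O(k^{-4/3})$. Choosing $T$ close to $1$, then $\theta$ small, then $k$ large proves $(b)$.
\end{proof}

\subsection{From algorithms to martingales}

The coefficients $\hat a_\alpha$ in \eqref{eq:energy} may depend on all the observations. We condition on their approximate values, and pay for this with relative entropy. We use the following form of F\"ollmer's theorem \cite{Fol,Leo}.

\smallskip
\emph{Let $B$ be a Brownian motion in $\R^n$ independent of $\cF_0$, and let $(\cF_t)$ be generated by $\cF_0$ and $B$. Let $\cA\in\cF_1$ have positive probability, and put $\QQ=\PP(\,\cdot\,|\cA)$. Then $B_t=W_t+\int_0^t\theta_s\de s$, where $W$ is an $(\cF_t)$-Brownian motion under $\QQ$, $\theta$ is adapted, and $\E_\QQ\int_0^1|\theta_t|^2\de t\le2\log(1/\PP(\cA))$.}

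\begin{proof}[Proof of Theorem \ref{thm:sharp}$(b)$]
Let $\mathcal H$ be the sum of the first two terms on the right of \eqref{eq:energy}. With probability at least $1-1/n$ we have $\xi\le\sqrt{\log n/n}$. Let $\mathcal E$ be the event that $|g^\alpha|\le2\sqrt n$ and $\|Z_j\|_{\rm op}\le2\sqrt{|J_j|}+4\sqrt{\log n}$ for all $\alpha$ and $j$. By Gaussian concentration, $\PP(\mathcal E)\ge1-C/n$. It therefore suffices to show that any $x$ with $\PP(\mathcal E\cap\{\mathcal H\ge x\})\ge1/n$ obeys the bound in the theorem.

\emph{Conditioning.} The unit ball of $\R^K$ has an $n^{-2}$-net with at most $(3n^2)^K$ points. So there is a deterministic $a\in\R^K$, $|a|\le1$, such that the event
\[
\cA=\mathcal E\cap\{\mathcal H\ge x\}\cap\{|\hat a-a|\le n^{-2}\}
\]
satisfies $\log(1/\PP(\cA))\le CK\log n$. For $j\le k$ define
\[
\delta_j=\sum_{\alpha\in J_j}a_\alpha^2,\qquad t_j=\sum_{i\le j}\delta_i,\qquad y^j=\sqrt n\sum_{i\le j}\sum_{\alpha\in J_i}a_\alpha v_\alpha .
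\]
Also put $t_0=0$, $t_{k+1}=1$, $\delta_{k+1}=1-t_k$ and $y^{k+1}=\sigma$. Then $|y^j|^2=nt_j$, and on $\cA$ we have $\ip{\sigma,y^j}\ge n(t_j-n^{-2})$.

Build a Brownian motion $B$ in $\R^n$ by setting $B_{t_j}-B_{t_{j-1}}=\sum_{\alpha\in J_j}a_\alpha g^\alpha$ for $j\le k$. Interpolate with independent Brownian bridges, and continue independently after $t_k$. Let $\cF_0$ be generated by $\omega$, the $Z_j$, and the residuals $g^\alpha-a_\alpha(B_{t_j}-B_{t_{j-1}})/\delta_j$ for $\alpha\in J_j$. When $\delta_j=0$, the residual is $g^\alpha$ itself. By Lemma \ref{lem:cond}, $\cF_0$ is independent of $B$. The observations of round $j$ are $\cF_{t_j}$-measurable. Hence $\cA\in\cF_1$, and \emph{$y^j$ is $\cF_{t_{j-1}}$-measurable for every $j\le k+1$}. This is where the order of the rounds is used.

On $\cA$, replace $\hat a$ by $a$ and $\Pi_j\sigma$ by $y^j$ in $\mathcal H$. Since $|\Pi_j\sigma-y^j|\le n^{-3/2}$, this costs $O(1/n)$. Bounding the terms in $Z_j$ by their operator norms, we find that on $\cA$,
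\begin{equation}\label{eq:x}
x\le\frac1n\sum_{j=1}^{k+1}\ip{\sigma-y^j,B_{t_j}-B_{t_{j-1}}}+\Big(\frac Kn\sum_j\delta_j^2\Big)^{1/2}+C\sqrt{\frac{\log n}n}.
\end{equation}

\emph{The scalar martingale.} Work under $\QQ=\PP(\,\cdot\,|\cA)$, with $W$ and $\theta$ given by F\"ollmer's theorem. Let $\mu_t=\E_\QQ\{\sigma|\cF_t\}$. Choose an independent uniform index $\iota\in\{1,\dots,n\}$ and add it to $\cF_0$. Then $W_\iota$ is a scalar Brownian motion, and $S=\sigma_\iota$ has conditional expectation $N_t=(\mu_t)_\iota$. Put $\rho=2n^{-2}$. For $t\ge t_{j-1}$,
\begin{equation}\label{eq:proj}
0\le\frac1n\E_\QQ|\mu_t-y^j|^2=\E_\QQ N_t^2-\frac2n\E_\QQ\ip{\sigma,y^j}+t_j\le\E_\QQ N_t^2-t_j+\rho .
\end{equation}
So \eqref{eq:ahead} holds, and Lemma \ref{lem:delay} applies. For $t\in I_j$, the right side of \eqref{eq:proj} is at most $F(t)$.

Since $y^j$ is $\cF_{t_{j-1}}$-measurable, the first term on the right of \eqref{eq:x} has $\QQ$-expectation
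\[
\E_\QQ\{SW_{\iota,1}\}+\frac1n\sum_j\int_{I_j}\E_\QQ\ip{\mu_t-y^j,\theta_t}\de t\le\Ps-\ell+\frac\rho2+C\Big(\frac{K\log n}n\int_0^1F\Big)^{1/2}.
\]
Take expectations in \eqref{eq:x}, and use Lemma \ref{lem:delay}$(a)$ and then Young's inequality:
\begin{align*}
x&\le\Ps-\ell+C\ell^{2/5}\Big(\frac{K\log n}n\Big)^{1/2}+C\sqrt{\frac{\log n}n}\\
&\le\Ps-(1-\eta)\ell+C_\eta\Big(\frac{K\log n}n\Big)^{5/6}+C\sqrt{\frac{\log n}n}.
\end{align*}
Lemma \ref{lem:delay}$(b)$ completes the proof, after renaming $\eta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Q}]
Theorem \ref{thm:known}$(i)$, Gaussian concentration, and Theorem \ref{thm:sharp}$(a)$ with $k=\lfloor\sqrt n\rfloor$ show that $\OPT/n=\Ps+O(n^{-1/2})$ in probability. Thus $(1-\eps)\OPT/n=\Ps-(1+o(1))\Ps\eps$ in probability. Fix a small $\eta>0$. Apply Theorem \ref{thm:sharp}$(a)$ with $k=\lceil(\kappa+2\eta)/(\Ps\eps)\rceil$, and Theorem \ref{thm:sharp}$(b)$ with $K=k=\lfloor(\kappa-2\eta)/(\Ps\eps)\rfloor$. The assumption on $\eps_n$ makes all error terms $o(\eps)$. So the success probability tends to one in the first case and to zero in the second.
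\end{proof}

\section{Linear time}\label{sec:fast}

A matrix over a small alphabet can be applied to a vector in $o(n^2)$ operations, by the `mailman' algorithm of Liberty and Zucker \cite{LZ}. Rounding $A$ destroys the Gaussian law on which Theorem \ref{thm:analysis} relies. We restore it by adding a small Gaussian matrix, using the smoothing of lattice Gaussians \cite{MR}. That matrix is sampled lazily, as in \cite{Lu}, and is never stored.

\begin{proof}[Proof of Theorem \ref{thm:main}$(b)$]
As before we may assume that $k=\lceil4/\eps\rceil\le\sqrt n$, and that $n$ is large. Let $\nu=c_1\eps$ with $c_1$ a small constant, $h=\nu/\sqrt{\log n}$, and $r=\lceil4\sqrt{\log n}/h\rceil$. Write $\varphi_s$ for the density of $\normal(0,s^2)$, and $\Psi$ for the standard Gaussian upper tail.

\emph{Rounding.} Define thresholds by $x_r=rh$ and $\Psi(x_l)=\Psi(x_{l+1})+h\varphi_1(lh)$ for $1\le l<r$. As $\varphi_1$ decreases on $[0,\infty)$, we have $x_l\in[(l-1)h,lh]$. Let
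\[
R(x)=h\,{\rm sign}(x)\,\#\{l:\ x_l\le|x|\}.
\]
This odd function takes $q=2r+1$ values and is evaluated in $O(1)$ operations. It satisfies $|R(x)-x|\le h$ for $|x|\le rh$. Put $\hat A_{ij}=R(\sqrt nA_{ij})/\sqrt n$ for $i\ne j$, and $\hat A_{ii}=A_{ii}$. With an independent $\tilde A\sim\GOE(n)$, define
\[
A'=(\hat A+\nu\tilde A)/\sqrt{1+\nu^2}.
\]

\emph{The law of $A'$.} By Poisson summation, for $s^2\ge\nu^2/2$ and all $y$,
\begin{equation}\label{eq:poisson}
\sum_{z\in h\mathbb Z}h\varphi_s(z-y)=1+O(e^{-2\pi^2s^2/h^2})=1+O(n^{-9}).
\end{equation}
For $G$ standard Gaussian, $R(G)$ gives mass $h\varphi_1(z)$ to each $z\in h\mathbb Z$ with $0<|z|<rh$. By \eqref{eq:poisson} with $s=1$, its law is within $O(n^{-8})$ in total variation of the measure with masses $h\varphi_1(z)$ on all of $h\mathbb Z$. The convolution of that measure with $\varphi_\nu$ has density
\[
\varphi_{\sqrt{1+\nu^2}}(y)\sum_{z\in h\mathbb Z}h\varphi_s\Big(z-\frac y{1+\nu^2}\Big),\qquad s^2=\frac{\nu^2}{1+\nu^2}.
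\]
Using \eqref{eq:poisson} again and summing over entries, the law of $A'$ is within $Cn^{-6}$ of $\GOE(n)$.

\emph{Accuracy.} With probability $1-O(n^{-6})$, all off-diagonal entries satisfy $\sqrt n|A_{ij}|\le rh$. Given this event, the entries of $\hat A-A$ above the diagonal are independent, symmetric, and bounded by $h/\sqrt n$. Apply Hoeffding's inequality with a union bound over $\sigma$, and recall that $\|A\|_{\rm op},\|\tilde A\|_{\rm op}\le3$ with probability $1-Ce^{-cn}$. With probability at least $1-Cn^{-6}$ we get
\[
\max_{\sigma\in\{+1,-1\}^n}\frac1{2n}|\ip{\sigma,(A'-A)\sigma}|\le C\nu\le\eps/8 .
\]
Run the algorithm of part $(a)$ on $A'$. By \eqref{eq:tail1} for $A'$ and \eqref{eq:tail2} for $A$, its output is $\eps$-optimal for $A$ with the stated probability.

\emph{Complexity.} The queries $v_j$ are orthonormal. As in the proof of Lemma \ref{lem:cond}, $\tilde Av_j$ can be sampled from its conditional law, given the earlier products, in $O(jn)$ operations.

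For the off-diagonal part of $\hat A$, note that $q=O(\eps^{-1}\log n)\le n$. Split the columns into groups of $b=\lfloor\log n/\log q\rfloor$. For each row and each group, store the index of the corresponding pattern of $b$ symbols. This takes $O(n^2)$ operations, once. To multiply by a vector, tabulate for each group the scalar products of all $q^b\le n$ patterns with that part of the vector. Extending the patterns one symbol at a time, this takes $O(q^b)$ operations. Each row then needs one look-up and one addition per group.

A product thus costs $O(n^2/b)$. The total cost is $O(n^2+kn^2\log q/\log n+k^2n)$, which is the claimed bound since $k\le\sqrt n$.
\end{proof}

\end{document}
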